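\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Br}{\op{Br}}
\newcommand{\Gal}{\op{Gal}}
\newcommand{\Pic}{\op{Pic}}
\newcommand{\rk}{\op{rk}}
\newcommand{\inv}{\op{inv}}
\newcommand{\Ob}{\op{Ob}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}

\title{Splitting curves of division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask which genera occur among the curves splitting a given Brauer class. We answer this completely for tame totally ramified division algebras over henselian fields. For example, if $p$ is an odd prime, the least genus of a curve splitting a sum of $r$ generic symbols of degree $p$ over a field of iterated Laurent series is exactly $1+(r-1)p^r$. It follows that the genus needed to split a class admits no linear bound in the index, and that the question of Clark and Saltman on splitting by curves of genus $1$ has a negative answer in every non-squarefree index other than $4$. We also settle their question over finitely generated fields: every Brauer class over such a field is split by a curve of genus $1$ if and only if the field is finite or global.
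\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the splitting fields of transcendence degree $1$ of a Brauer class. Krashen and Lieblich \cite{KL} sort these fields by genus, and show that those of genus at most $1$ can fail to separate infinitely many classes. We take up the question underlying this subdivision: given $\alpha\in\Br(k)$, for which $g$ is there a curve of genus $g$ whose function field splits $\alpha$? Unless we call it nodal, a curve is smooth, projective and geometrically connected.

If $\alpha$ has index $n$, the canonical divisor forces $n\mid 2g-2$. This condition is empty for $g=1$, and Clark and Saltman asked whether genus $1$ always occurs. It does for $n\le 5$ (see \cite{dJH}), and Antieau, Auel and Scavia \cite{AAS} recently proved that it does over number fields, following partial results in \cite{AA}. In general it does not. Reichstein and Scavia \cite{RS} showed that
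\[
(t_1,t_2)_p+\dots+(t_{2r-1},t_{2r})_p\in\Br\big(k_0(\!(t_1)\!)\cdots(\!(t_{2r})\!)\big)
\]
is split by no curve of genus $1$ when $r\ge 6$ and $p$ is odd, or $r\ge7$ and $p=2$. Their result also bounds the dimension of a splitting torsor under an abelian variety, and it is extended to other algebraic groups in \cite{ORS}.

What happens in higher genus? We determine all genera of splitting curves for these classes, and more generally for every totally ramified tensor product of symbol algebras of degrees $n_r\mid\dots\mid n_1$ over a henselian field of residue characteristic not dividing $n=\prod n_i$. Let $w$ count each $n_i=2$ once and each $n_i>2$ twice. Then genus $g$ occurs if and only if
\[
n\mid 2g-2\qquad\text{and}\qquad 2g-2\ge (w-2)\,n
\]
(Theorem~\ref{main}). For the class displayed above, the least genus is $1+(r-1)p^r$ if $p$ is odd and $1+(r-2)2^{r-1}$ if $p=2$. So genus $1$ fails already in indices $8$ and $9$, and for fixed $p$ the least genus grows like $n\log n$. The lower bound passes to the generic division algebra, which is split by no curve of genus $1$ unless its degree is squarefree or $4$ (Corollary~\ref{generic}).

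One may instead fix the field and ask whether genus $1$ suffices for all of its Brauer classes. We show that for a finitely generated field this happens exactly when the field is finite or global (Theorem~\ref{fg}). The case of number fields is the theorem of \cite{AAS}. We prove the positive answer for global function fields, including classes of order divisible by the characteristic, and the negative answer for all the remaining fields, beginning with $\Q(t)$ and $\F_q(x,y)$.

We do not determine the least genus for the generic division algebra, and we do not decide whether cyclic classes over arbitrary fields are split in genus $1$ (see Question~\ref{question}).

\section{Preliminaries on symbols and ramification}

We begin by translating the splitting of a totally ramified class into a statement about an alternating pairing. For finite splitting fields this point of view goes back to Tignol and Amitsur \cite{TA}; see also \cite{RY,RS}.

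Fix $r\ge1$ and integers $n_r\mid\dots\mid n_1$ greater than $1$. Put $n=\prod n_i$ and $\Lambda=\bigoplus\Z/n_i$. Let $(k,v)$ be a valued field, with value group $\Gamma$ of any rank and residue characteristic $\ell\ge0$ not dividing $n$. When $\ell=0$, the condition ``prime to $\ell$'' is empty. Assume that $k$ contains a primitive $n_1$-th root of unity $\zeta$, and form symbols of degree $n_i$ using $\zeta_i=\zeta^{n_1/n_i}$.

\begin{defn}
A class $\alpha\in\Br(k)$ is \textbf{totally ramified of type $\Lambda$} if $\alpha=\sum_{i=1}^r(a_i,b_i)_{n_i}$, where the elements $v(a_i)/n_i$ and $v(b_i)/n_i$ generate a subgroup of order $n^2$ in $(\Gamma\otimes\Q)/\Gamma$.
\end{defn}

Such a class has index $n$. Over a henselian field, every nontrivial totally ramified central division algebra of degree prime to $\ell$ has a class of this form \cite{TW}.

Let $H=\Lambda\oplus\Lambda$, and let $\rho:\Gal_k\to H$ record the action of the absolute Galois group on the $n_i$-th roots of the $a_i$ and the $b_i$. These roots generate an extension of ramification index $n^2$, so an inertia group of $v$ maps onto $H$. The bilinear form
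\[
\eta\big((x,y),(x',y')\big)=\prod_i\zeta_i^{x_iy_i'}
\]
is a $2$-cocycle on $H$ whose pullback by $\rho$ represents $\pm\alpha$. The associated central extension $\widetilde H$ of $H$ by $\mu_{n_1}$ has commutator pairing $\eta(h,h')/\eta(h',h)$, which is alternating and nondegenerate. Orthogonality and isotropy in $H$ will refer to this pairing.

\begin{lem}\label{orthogonal}
Let $F/k$ be a splitting field of $\alpha$ containing all roots of unity of order prime to $\ell$. Let $I\subset Z\subset\Gal_F$ be the inertia and decomposition groups of a valuation of residue characteristic $\ell$. Then $\rho(I)$ is orthogonal to $\rho(Z)$.
\end{lem}
\begin{proof}
Since $H^2(F,\mu_{n_1})$ injects into $\Br(F)$, the map $\rho$ lifts to a homomorphism $\Gal_F\to\widetilde H$. The lift kills the wild inertia group $P$, because $\widetilde H$ has order prime to $\ell$. The conjugation action of $Z$ on $I/P$ is given by its action on roots of unity of order prime to $\ell$, and so is trivial. Hence the images of $I$ and $Z$ in $\widetilde H$ commute.
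\end{proof}

We will measure finite abelian groups by the following quantity. We write $\rk A$ for the least number of generators of $A$.

\begin{defn}
The \textbf{weight} of a finite abelian group $A$ is $w(A)=\rk A+\rk 2A$.
\end{defn}

Thus each invariant factor equal to $2$ contributes $1$, and each larger one contributes $2$. In particular $w(H)=2w(\Lambda)$. The weight does not increase on passing to subgroups or quotients.

\begin{lem}\label{weight}
For finite abelian groups $B\subset A$ we have $w(A)\le w(B)+w(A/B)$. If $I\subset H$ is isotropic, then $w(H/I)\ge w(\Lambda)$.
\end{lem}
\begin{proof}
Filtering $A/B$ by its invariant factors, we may assume it is cyclic. Then each of the two ranks grows by at most $1$ from $B$ to $A$, and it remains to see that they cannot both grow when $[A:B]=2$. If $2A\ne 2B$, then $[2A:2B]=2$, so $|A/2A|=|B/2B|$. As $A$ and $B$ have the same odd part, this gives $\rk A=\rk B$.

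If $I$ is isotropic, it embeds in the character group of $H/I$. Hence $w(H)\le w(I)+w(H/I)\le 2w(H/I)$.
\end{proof}

\section{Actions of abelian groups on nodal curves}

The stable reduction of a splitting curve carries an action of an abelian group, and Lemma~\ref{orthogonal} constrains this action on every component. In this section we turn these constraints into a bound on the genus. We work over an algebraically closed field, and all finite groups have order invertible in it.

\begin{notn}
Let a finite group $G$ act on a nodal curve $Y$. By a component we mean a component $D$ of the normalization, and by a branch we mean a point of the normalization lying over a node. We write $G_D$ and $G_x$ for stabilizers, and $N_D\subset G_D$ for the subgroup acting trivially on $D$.
\end{notn}

\begin{prop}\label{nodal bound}
Let $G$ be a finite abelian group acting on a connected projective nodal curve $Y$ of arithmetic genus $g\ge1$. Let $\rho:G\to H$ be a surjection such that $\rho(N_D)$ is orthogonal to $\rho(G_D)$ for every component $D$. Then $2g-2\ge(w(\Lambda)-2)n$.
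\end{prop}

The proof rests on an estimate for a single component.

\begin{lem}\label{orbifold}
Let a finite abelian group $\Delta$ act faithfully on a curve $D$. Let $S\subset D$ be a union of $d\ge1$ orbits, and suppose that
\[
\chi=\frac{2g(D)-2+|S|}{|\Delta|}\ge 0 .
\]
Let $x\in S$ and let $Q$ be a quotient of $\Delta/\Delta_x$. Then $w(Q)+d-2\le3\chi$. The factor $3$ can be replaced by $2$ if $2Q=0$, and by $1$ if $Q=0$.
\end{lem}
\begin{proof}
Let $h$ be the genus of $D/\Delta$, and let $e_1,\dots,e_c\ge 2$ be the orders of the stabilizers of the nonfree orbits outside $S$. By the Hurwitz formula,
\[
\chi=2h-2+d+\theta,\qquad \theta=\sum_j(1-1/e_j).
\]
In particular $\chi\ge d-2$, which settles the case $Q=0$.

By the structure of the tame fundamental group, $\Delta$ is generated by $2h$ elements together with $d+c$ inertia generators whose sum is zero. One of the $d$ generators coming from $S$ dies in $Q$. Put $\epsilon=1$ if $2Q=0$ and $\epsilon=2$ otherwise. Every cyclic subgroup of $Q$ has weight at most $\epsilon$, and one of order dividing $e_j$ has weight at most $(\epsilon+1)(1-1/e_j)$. We use Lemma~\ref{weight} to show that $w(Q)+d-2\le(\epsilon+1)\chi$.

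If $d\ge2$, the relation lets us omit a second generator coming from $S$. So $w(Q)\le\epsilon(2h+d-2)+(\epsilon+1)\theta$, which suffices.

If $d=1$ and $h\ge1$, then $w(Q)\le2\epsilon h+(\epsilon+1)\theta$, which suffices because $\epsilon\le 2h$.

If $d=1$ and $h=0$, then $\chi\ge0$ gives $c\ge2$, and we need $w(Q)\le(\epsilon+1)\theta-\epsilon$. We may omit any one of the $c$ generators, so we are done if $(\epsilon+1)(1-1/e_j)\ge\epsilon$ for some $j$. This is clear for $\epsilon=1$. If $\epsilon=2$, then some $e_j$ is at least $3$, since $2Q\neq0$, and the inequality holds for that $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nodal bound}]
Write $S_D$ for the set of branches on $D$. Deleting all rational components with $|S_D|=1$ preserves connectedness, the genus and the hypotheses. Repeating this, we may assume that $2g(D)-2+|S_D|\ge0$ for every $D$.

Suppose first that $Y$ is smooth. Then $\rho(N_Y)$ is orthogonal to $H$, so $H$ is a quotient of $\Delta=G/N_Y$. Put $\chi=(2g-2)/|\Delta|$. We claim that $w(H)\le3\chi+4$. If $\Delta$ acts freely, it is generated by $\chi+2$ elements and the claim is clear. Otherwise apply Lemma~\ref{orbifold} to a single orbit whose stabilizer has order $e\ge2$. With Lemma~\ref{weight} this gives
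\[
w(H)\le w(\Z/e)+1+3(\chi+1/e)\le 3\chi+4 .
\]
Therefore $(w(\Lambda)-2)n\le\frac32\chi n\le\chi n^2\le 2g-2$.

Now suppose that $Y$ has a node. As $Y$ is connected, we may choose representatives $D_1,\dots,D_s$ for the orbits of components, and branches $x_i\in D_i$, such that for $i\ge2$ the branch opposite to $x_i$ lies on some $D_j$ with $j<i$. Write $G_i=G_{D_i}$ and $N_i=N_{D_i}$, and let $d_i$ be the number of $G_i$-orbits in $S_{D_i}$.

Call an orbit of nodes inverted if some element of $G$ exchanges the two branches at one of its nodes. The nodes under $x_2,\dots,x_s$ lie in distinct orbits, none of them inverted. Among the other orbits of nodes, let $\iota$ be the number which are inverted and $b$ the number which are not. Counting orbits of branches gives $\sum d_i=2(s-1)+2b+\iota$, that is,
\begin{equation}\label{count}
2b+\iota-2=\sum_i(d_i-2).
\end{equation}

In each of these $b+\iota$ orbits choose a node with one branch on some $D_i$, and an element $\gamma\in G$ such that the other branch lies on some $\gamma D_j$. For an inverted orbit we take $\gamma$ to exchange the branches, so that $\gamma^2\in G_i$. Let $G'$ be generated by the $G_i$ and these elements $\gamma$. By construction, every component adjacent to some $D_i$ is a $G'$-translate of some $D_j$. By connectedness every component is such a translate, and since $G_1\subset G'$ it follows that $G'=G$.

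The group $G_{x_1}/N_1$ is cyclic, and $\rho(N_1)$ is orthogonal to $\rho(G_1)$. Hence $I=\rho(G_{x_1})$ is isotropic. We build $H$ from $I$ by adjoining $\rho(G_1),\dots,\rho(G_s)$ in turn, and then the elements $\rho(\gamma)$. For $i\ge2$ the group $G_{x_i}$ fixes the opposite branch, and so lies in an earlier $G_j$. Thus for $1\le i\le s$ the $i$-th step is a quotient of
\[
Q_i=\rho(G_i)/\rho(G_{x_i}).
\]
The last $b+\iota$ steps are cyclic, and those coming from inverted orbits have order at most $2$. Lemma~\ref{weight} and \eqref{count} now give
\begin{equation}\label{generators}
w(\Lambda)-2\le w(H/I)-2\le\sum_i\big(w(Q_i)+d_i-2\big).
\end{equation}

On the other hand, let $\chi_i\ge0$ be the number attached in Lemma~\ref{orbifold} to the action of $G_i/N_i$ on $(D_i,S_{D_i})$. Computing the degree of the dualizing sheaf on each component, we find
\begin{equation}\label{degree}
2g-2=\sum_i[G:N_i]\,\chi_i .
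\end{equation}
The subgroup $M_i=\rho(N_i)$ is isotropic, so $[H:M_i]=n\lambda_i$ for an integer $\lambda_i$ with $|M_i^\perp/M_i|=\lambda_i^2$. By hypothesis, $Q_i$ is a subquotient of $M_i^\perp/M_i$. So $Q_i=0$ if $\lambda_i=1$. If $\lambda_i=2$, then $M_i^\perp/M_i\cong(\Z/2)^2$, as it carries a nondegenerate alternating pairing, and so $2Q_i=0$. In every case Lemma~\ref{orbifold} yields
\[
[G:N_i]\,\chi_i\ge n\lambda_i\chi_i\ge n\big(w(Q_i)+d_i-2\big).
\]
Summing over $i$ and using \eqref{generators} and \eqref{degree} completes the proof.
\end{proof}

\section{Splitting Brauer classes by smoothing}

We next construct splitting curves. A cyclic splitting field gives rise to a polygon of lines in a Severi--Brauer variety, which can be smoothed over a large field. The polygon is attributed to Artin and the smoothing is folklore; see \cite{AAS}. We replace the polygon by a Cayley graph.

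Recall that $k$ is large if it is existentially closed in $k(\!(s)\!)$, so that every finitely generated $k$-subalgebra of $k(\!(s)\!)$ admits a $k$-homomorphism to $k$. Fields with a nontrivial henselian valuation are large \cite{Pop1,Pop2}.

\begin{prop}\label{construction}
Let $k$ be a large field, and let $\alpha\in\Br(k)$ be split by a Galois extension $K/k$ of degree $n$. Suppose that $\Gal(K/k)$ is generated by $\sigma_1,\dots,\sigma_b,\tau_1,\dots,\tau_\iota$, where repetitions are allowed and each $\tau_j$ has order $2$. Then $\alpha$ is split by a curve whose genus satisfies $2g-2=(2b+\iota-2)n$.
\end{prop}
\begin{proof}
Over the fixed field of $\tau_j$, the class $\alpha$ is represented by a possibly split quaternion algebra containing $K$. Its conic $B_j$ splits $\alpha$ and has a closed point $z_j$ with residue field $K$. Choose distinct $K$-points $x_i,x_i',y_j$ on $\mathbb P^1_K$. In the $k$-scheme $\widetilde Y=\mathbb P^1_K\sqcup\bigsqcup_j B_j$, glue $x_i$ to $x_i'$ along the automorphism $\sigma_i$ of $K$, and glue $y_j$ to $z_j$. This gives a projective nodal curve $Y/k$ with normalization $\nu:\widetilde Y\to Y$.

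Geometrically, $Y$ has $n$ lines indexed by $\Gal(K/k)$. The line $\gamma$ meets the line $\gamma\sigma_i$, and is joined to the line $\gamma\tau_j$ by a conic. So $Y$ is geometrically connected, with $n+\iota n/2$ rational components and $(b+\iota)n$ nodes. Its arithmetic genus is therefore the number $g$ in the statement.

Let $i:Z\to Y$ be the inclusion of the nodes. Taking the ratio of the values on the two branches gives an exact sequence of \'etale sheaves
\[
1\to\Gm\to\nu_*\Gm\to i_*\Gm\to1 .
\]
Since $\Pic(Z)=0$, the map $\Br(Y)\to\Br(\widetilde Y)$ is injective, and so $\alpha_Y=0$.

Deformations of a projective nodal curve are unobstructed, and any first order deformations of its nodes can be realized globally \cite[\S1]{DM}. By Grothendieck's existence theorem, $Y$ is thus the special fiber of a regular scheme $\mathcal Y$, projective and flat over $k[\![s]\!]$, whose generic fiber is a curve of genus $g$. For such a scheme $\Br(\mathcal Y)\to\Br(Y)$ is bijective \cite[Th\'eor\`eme~3.1]{Gro}. Hence the generic fiber splits $\alpha$, and admits a morphism to a Severi--Brauer variety of $\alpha$. Spread out the curve and the morphism to a smooth projective family with geometrically connected fibers over a finitely generated $k$-subalgebra of $k(\!(s)\!)$. Specializing to $k$ gives the required curve.
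\end{proof}

\section{Genera of splitting curves}

We now combine the two preceding sections.

\begin{thm}\label{main}
Let $\alpha\in\Br(k)$ be totally ramified of type $\Lambda$, and let $n=|\Lambda|$ be its index. If a curve of genus $g$ over $k$ splits $\alpha$, then
\[
n\mid 2g-2\qquad\text{and}\qquad 2g-2\ge(w(\Lambda)-2)\,n .
\]
If $k$ is henselian, then every $g$ satisfying these conditions is the genus of a curve splitting $\alpha$.
\end{thm}
\begin{proof}
Let $C$ be a splitting curve of genus $g$. The residue field of each closed point of $C$ splits $\alpha$, so $n$ divides the degree $2g-2$ of a canonical divisor. If $g=0$, then $\Lambda=\Z/2$ and the inequality holds. Assume $g\ge1$.

By the Schur--Zassenhaus theorem, the wild inertia group of $v$ has a complement in the inertia group. Replace $k$ by the perfect closure of the fixed field of such a complement. Now $k$ is henselian and contains all roots of unity of order prime to $\ell$. The group $\Gal_k$ is abelian of order prime to $\ell$, and still maps onto $H$. The residue field $\kappa$ is separably closed. It is also perfect, since for $\ell>0$ the field $k$ has no extension of degree $\ell$, so that each of its elements is an $\ell$-th power.

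Choose a nonempty finite \'etale subscheme $S\subset C$. The stack of stable pointed curves is proper with finite diagonal \cite{DM,Knu}. Hence there is a finite Galois extension $k'/k$, splitting $S$, such that $(C,S)_{k'}$ extends uniquely to a stable pointed curve $\mathcal C$ over the valuation ring of $k'$. Enlarging $k'$, we may assume that $\rho$ factors through $G=\Gal(k'/k)$. By uniqueness, $G$ acts semilinearly on $\mathcal C$, permuting the markings. It acts trivially on $\kappa$, and so acts by $\kappa$-automorphisms on the special fiber $Y$, a connected nodal curve of arithmetic genus $g$.

Let $D$ be a component of $Y$. At its generic point, $\mathcal C$ is \'etale over the affine line. The local ring there is thus essentially \'etale over a Gauss valuation ring, and so is a valuation ring of $k'(C)$, with residue field $\kappa(D)$. Its decomposition and inertia groups in $G=\Gal(k'(C)/k(C))$ are $G_D$ and $N_D$. These are the images of the corresponding subgroups of $\Gal_{k(C)}$, so $\rho(N_D)$ is orthogonal to $\rho(G_D)$ by Lemma~\ref{orthogonal}. The inequality now follows from Proposition~\ref{nodal bound}.

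Conversely, let $k$ be henselian, and write $2g-2=(\lambda-2)n$ with $\lambda\ge w(\Lambda)$ an integer. The field $K=k(a_1^{1/n_1},\dots,a_r^{1/n_r})$ splits $\alpha$ and has Galois group $\Lambda$. Take its standard generators, listing those of order $2$ among the $\tau_j$ and the others among the $\sigma_i$, so that $2b+\iota=w(\Lambda)$. If $n$ is even, add elements of order $2$ to the $\tau_j$ until $2b+\iota=\lambda$. If $n$ is odd, then $\lambda$ and $w(\Lambda)$ are even, and we add to the $\sigma_i$ instead. Proposition~\ref{construction} provides the curve.
\end{proof}

For an integer $n\ge2$, let $w(n)$ be the largest exponent of a prime in $n$ plus the largest exponent of an odd prime in $n$.

\begin{cor}\label{generic}
Let $k_0$ be a field of characteristic not dividing $n$. Every curve splitting the generic division algebra of degree $n$ over $k_0$ has genus at least $1+(w(n)-2)n/2$. In particular:
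\begin{enumerate}
\item if $n$ is not squarefree and $n\ne4$, this algebra is split by no curve of genus $1$;
\item there is no constant $c$ such that, for all $n$, every Brauer class of index $n$ is split by a curve of genus at most $cn$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\Lambda$ be the abelian group of order $n$ and squarefree exponent, so that $w(\Lambda)=w(n)$. The field $k=\overline{k_0}(t_1,\dots,t_{2r})$, with its lexicographic valuation, carries a division algebra $A$ which is totally ramified of type $\Lambda$.

A splitting curve of the generic algebra spreads out, together with the algebra and the morphism to its Severi--Brauer variety, over some model $U$ of the center. The generic algebra is versal: every central simple algebra of degree $n$ over an infinite extension $k$ of $k_0$ is its fiber at a point of $U(k)$ (see \cite{Sal}). So $A$ is split by a curve of the same genus, and Theorem~\ref{main} applies. Finally, $w(n)\ge3$ for the integers in (1), and $w(n)$ is unbounded.
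\end{proof}

\begin{rem}
The list in (1) cannot be enlarged by examples over large fields without solving Albert's cyclicity problem. Indeed, index $4$ is excluded by \cite{dJH}. A tensor product of cyclic algebras of coprime degrees is cyclic, so by Proposition~\ref{construction} an example of squarefree index would have a noncyclic factor of prime degree.
\end{rem}

Every division algebra of degree $n$ is split by the plane curve $\op{Nrd}(x+ya+zb)=0$ for general $a$ and $b$, which has genus $(n-1)(n-2)/2$. This leaves the following questions, of which the second is discussed in \cite{AAS}.

\begin{question}\label{question}
For fixed $p$ and $n=p^r$, where between $n\log n$ and $n^2$ does the least genus for the generic division algebra lie? Is every cyclic class, over every field, split by a curve of genus $1$?
\end{question}

\section{Curves of genus one over finitely generated fields}

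\begin{thm}\label{fg}
Let $k$ be finitely generated over its prime field. Every class in $\Br(k)$ is split by a curve of genus $1$ if and only if $k$ is finite or global.
\end{thm}

Finite fields have trivial Brauer group, and the statement for number fields is \cite[Theorem~1.1]{AAS}. The other cases are Propositions~\ref{global} and~\ref{nonglobal} below.

Both use the following facts. Let $E$ be an elliptic curve over a field $F$ and let $m\ge1$. We use flat cohomology, write $\delta:E(F)\to H^1(F,E[m])$ for the Kummer map, and form cup products with the Weil pairing. The theta group defines a quadratic form $\Ob:H^1(F,E[m])\to\Br(F)$ whose bilinear form is the cup product up to sign, and which vanishes on the image of $\delta$. See \cite{ON}, and \cite[\S4.1]{PR} for arbitrary characteristic. In particular,
\begin{equation}\label{cup}
2\Ob(x)=\pm\,x\cup x,\qquad \delta P\cup\delta Q=0 .
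\end{equation}
The next lemma is standard (compare \cite{ON,CK}).

\begin{lem}\label{obstruction}
For $x\in H^1(F,E[m])$ and $Q\in E(F)$, the class $x\cup\delta Q$ is split by a torsor under $E$. Conversely, a Brauer class split by a torsor under $E$ is of the form $\pm\Ob(x)$ for some $m$ and $x$.
\end{lem}
\begin{proof}
Let $C$ be the image of $x$ in $H^1(F,E)$. Over $F(C)$ the class $x$ lies in the image of $\delta$, so $x\cup\delta Q$ dies by \eqref{cup}.

A class split by a torsor $C$ is the obstruction attached to a point $L\in\Pic_C(F)$ \cite[Proposition~2.3]{KL}. After adding a divisor defined over $F$, we may assume $m=\deg L\ge3$. Let $x$ be the class of the $E[m]$-torsor $\{P\in C: mP\sim L\}$. Then $(C,L)$ is the twist of $(E,mO)$ by $x$, so the Severi--Brauer variety $|L|$ has class $\pm\Ob(x)$.
\end{proof}

\begin{prop}\label{global}
Over a global function field $k$, every Brauer class is split by a curve of genus $1$.
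\end{prop}
\begin{proof}
Let $\ell$ be the characteristic. Let $\alpha$ have order $n$, and let $S$ be the set of places with $\inv_v\alpha\ne0$. Put $m=2n=m'\ell^a$ with $\ell\nmid m'$, and fix distinct places $v_1,v_2\notin S$. Choose an elliptic curve $E/k$ and a point $Q\in E(k)$ such that:
\begin{enumerate}
\item at each $v\in S$, $E$ is a Tate curve with component group $\Z/m$, generated by the image of $Q$;
\item at $v_1$, $E$ is a Tate curve whose parameter is a uniformizer;
\item at $v_2$, $E$ is a ramified quadratic twist of a curve with good reduction.
\end{enumerate}
This is possible by weak approximation, since these are nonempty open conditions on the coefficients of $y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x$, with $Q=(0,0)$.

We claim that if $s\in H^1(k,E[m])$ is a multiple of $\delta Q$ at every place, then $2(s-c\,\delta Q)=0$ for some integer $c$. We may treat $E[\ell^a]$ and $E[m']$ separately.

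By (2), $E$ has no nonzero $\ell$-torsion over a separable closure of $k_{v_1}$, and hence none over $k^{\mathrm{sep}}$. As $k_{v_1}/k$ is separable, an $E[\ell^a]$-torsor with a $k_{v_1}$-point has a $k^{\mathrm{sep}}$-point. This point is unique, and therefore rational. So localization at $v_1$ is injective on $H^1(k,E[\ell^a])$, which proves the claim for this part.

For $E[m']$, let $K=k(E[m'])$. The classes $s$ and $\delta Q$ restrict to homomorphisms $f,f_0:\Gal_K\to E[m']$. Chebotarev's theorem, applied to the finite Galois extension of $k$ which they cut out, shows that $f(\sigma)\in\langle f_0(\sigma)\rangle$ for all $\sigma\in\Gal_K$. Hence $f=\phi\circ f_0$, where $\phi$ is an endomorphism of the image of $f_0$ preserving every cyclic subgroup. Write this image as $\langle y\rangle\oplus B$ with $y$ of maximal order, and let $\phi(y)=cy$. Evaluating on $y+z$ for $z\in B$ shows that $\phi$ is multiplication by $c$. Thus $s-c\,\delta Q$ is inflated from $H^1(\Gal(K/k),E[m'])$. By (3), $\Gal(K/k)$ contains the central element $-1$, so this cohomology group is killed by $2$. The claim follows.

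Let $W$ be the profinite group $\prod_v\langle(\delta Q)_v\rangle$, and consider the map to its discrete dual
\[
\Phi:H^1(k,E[m])\to W^*,\qquad \Phi(x)\big((s_v)_v\big)=\sum_v\inv_v(x\cup s_v).
\]
Poitou--Tate duality, valid for every $m$ \cite{Ces}, says that an adelic class is global if and only if it is orthogonal to all global classes. So the annihilator of the image of $\Phi$ consists of the global elements of $W$. By Pontryagin duality, every character of $W$ vanishing on these elements is in the image of $\Phi$.

By (1), $(\delta Q)_v$ has order $m$ for $v\in S$. We may therefore define $\varphi\in W^*$ by
\[
\varphi\big((c_v(\delta Q)_v)_v\big)=\sum_{v\in S}c_v\inv_v\alpha .
\]
It kills $\delta Q$ by reciprocity. It kills the $2$-torsion of $W$, since $2c_v\equiv0\pmod m$ implies $n\mid c_v$. By the claim, it kills all global elements. So $\varphi=\Phi(x)$ for some $x$. Then $x\cup\delta Q$ and $\alpha$ have the same local invariants, and hence are equal. We conclude by Lemma~\ref{obstruction}.
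\end{proof}

For the negative direction we use classes of the shape that Brussel \cite{Bru} used to construct noncrossed products over $\Q(t)$.

\begin{prop}\label{nonglobal}
Let $k$ be a finitely generated field which is neither finite nor global. For every sufficiently large prime $p$, some $p$-primary class in $\Br(k)$ is split by no curve of genus $1$.
\end{prop}
\begin{proof}
Write $k$ as a finite separable extension of $k_0(x_1,\dots,x_d,t)$, where $d\ge0$ and $k_0$ is $\Q$ or $\F_\ell(x_0)$. After translating $t$ by an element of $k_0$, the extension is unramified at $t=0$. Then $k$ embeds in $F=\kappa(\!(t)\!)$, where $\kappa$ is the perfect closure of a finite extension $\kappa_0$ of $k_0(x)=k_0(x_1,\dots,x_d)$. Take a prime $p\ge5$, different from the characteristic, such that
\begin{enumerate}
\item $p\nmid[\kappa_0:k_0(x)]$ and $[\kappa(\mu_p):\kappa]>2$;
\item no elliptic curve over $\kappa$ has a rational point of order $p$.
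\end{enumerate}
All large $p$ satisfy (1). For (2), a $\kappa$-point of the modular curve $Y_1(p)$ gives a $\kappa_0$-point, after applying a power of Frobenius if necessary. If this point is algebraic over the prime field, then $p$ is bounded by Merel's uniform bound for torsion over a number field \cite{Mer}, or by the Hasse bound. Otherwise $X_1(p)$ is dominated by a model of $\kappa_0$. Its genus is then at most the dimension of the Albanese variety of that model, which again bounds $p$.

Choose a place $u$ of $k_0$ whose residue field $\F_q$ has $q\equiv1\pmod p$, and let $p^s$ exactly divide $q-1$. By the Grunwald--Wang theorem there is a character $\chi\in H^1(k_0,\Z/p)$ ramified at $u$. Choose $\beta\in\Br(k_0)$ of order $p^{s+1}$, and put
\[
\alpha=\beta+(\chi,t).
\]
Over $F$, this class has residue $\chi_\kappa\ne0$. Suppose that $\alpha_F$ is split by a torsor under an elliptic curve $E/F$. Taking $p$-primary parts in Lemma~\ref{obstruction} and \eqref{cup}, we get $2\alpha_F=\pm\,\xi\cup\xi$ for some $j$ and some $\xi\in H^1(F,E[p^j])$.

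Suppose first that $E$ has potentially good reduction. The inertia group of $F$ then acts on $E[p^j]$ through automorphisms of the reduction $\overline E$ \cite{ST}. These form a group of order dividing $24$. A nontrivial automorphism $\gamma$ has $\deg(1-\gamma)\le4$, and so fixes no point of order $p$. Hence if the action is nontrivial, the prime-to-$p$ part of inertia has no nonzero invariants. In that case $H^1(F,E[p^j])=0$, which is impossible. If the action is trivial, then $E$ has good reduction, and there is an exact sequence
\[
0\to H^1(\kappa,\overline E[p^j])\to H^1(F,E[p^j])\to\op{Hom}_\kappa(\mu_{p^j},\overline E[p^j]).
\]
The last group vanishes: otherwise $\mu_p\subset\overline E$, and by the Weil pairing $\overline E/\mu_p$ would have a rational point of order $p$. So $\xi$ is unramified, and therefore so is $\alpha_F$, a contradiction.

Thus $E$ becomes a Tate curve over an extension $F_1/F$ of degree at most $2$, and there $E[p^j]$ is an extension of $\Z/p^j$ by $\mu_{p^j}$. The image of $\xi$ in $H^1(F_1,\Z/p^j)$ defines a cyclic extension $F_2/F_1$, of degree $p^i$ say. Over $F_2$ the class $\xi$ comes from the isotropic subgroup $\mu_{p^j}$, so $F_2$ splits $\alpha$. Let $\kappa_1\subset\kappa_2$ be the residue fields. By (1) we have $\mu_p\not\subset\kappa_1$, so $F_2/F_1$ is unramified and $\kappa_2/\kappa_1$ is cyclic of degree $p^i$. Taking residues shows that $\chi$ dies in $\kappa_2$. Then $(\chi,t)$ dies in $F_2$, and so $\beta$ dies in $F_2$ and hence in $\kappa_2$.

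Now $\kappa_1$ is a union of finite extensions of $k_0(x)$ of degree prime to $p$. So $\beta$ still has order $p^{s+1}$ over $\kappa_1$, which gives $i\ge s+1$. Extend $u$ to $k_0(x)$ by the Gauss valuation, and then to $\kappa_1$. For the same reason, $\chi$ is still ramified at $u$ over $\kappa_1$, and the residue field of $u$ does not contain $\mu_{p^{s+1}}$. The subextension of degree $p$ in $\kappa_2/\kappa_1$ is the one defined by $\chi$, so $\kappa_2/\kappa_1$ is totally and tamely ramified at $u$. The residue field of $u$ therefore contains $\mu_{p^i}$. This gives $i\le s$, a contradiction.
\end{proof}

\begin{thebibliography}{ORS26}

\bibitem[AA21]{AA} B. Antieau and A. Auel, \emph{Explicit descent on elliptic curves and splitting Brauer classes}, arXiv:2106.04291.

\bibitem[AAS26]{AAS} B. Antieau, A. Auel and F. Scavia, \emph{Splitting Brauer classes by genus one curves over number fields}, arXiv:2607.26915.

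\bibitem[Bru95]{Bru} E. Brussel, \emph{Noncrossed products and nonabelian crossed products over $\Q(t)$ and $\Q(\!(t)\!)$}, Amer. J. Math. 117 (1995).

\bibitem[\v{C}es15]{Ces} K. \v{C}esnavi\v{c}ius, \emph{Poitou--Tate without restrictions on the order}, Math. Res. Lett. 22 (2015).

\bibitem[CK12]{CK} M. Ciperiani and D. Krashen, \emph{Relative Brauer groups of genus 1 curves}, Israel J. Math. 192 (2012).

\bibitem[dJH12]{dJH} A. J. de Jong and W. Ho, \emph{Genus one curves and Brauer--Severi varieties}, Math. Res. Lett. 19 (2012).

\bibitem[DM69]{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969).

\bibitem[Gro68]{Gro} A. Grothendieck, \emph{Le groupe de Brauer III}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.

\bibitem[KL22]{KL} D. Krashen and M. Lieblich, \emph{Transcendental splitting fields of division algebras}, arXiv:2203.15951.

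\bibitem[Knu83]{Knu} F. Knudsen, \emph{The projectivity of the moduli space of stable curves II}, Math. Scand. 52 (1983).

\bibitem[Mer96]{Mer} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996).

\bibitem[O'N02]{ON} C. O'Neil, \emph{The period-index obstruction for elliptic curves}, J. Number Theory 95 (2002).

\bibitem[ORS26]{ORS} D. Ofek, Z. Reichstein and F. Scavia, \emph{Finite abelian subgroups of algebraic groups}, arXiv:2608.01595.

\bibitem[Pop96]{Pop1} F. Pop, \emph{Embedding problems over large fields}, Ann. of Math. 144 (1996).

\bibitem[Pop10]{Pop2} F. Pop, \emph{Henselian implies large}, Ann. of Math. 172 (2010).

\bibitem[PR12]{PR} B. Poonen and E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. 25 (2012).

\bibitem[RS26]{RS} Z. Reichstein and F. Scavia, \emph{Brauer classes not split by genus one curves}, Invent. Math. (2026), arXiv:2508.07447.

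\bibitem[RY01]{RY} Z. Reichstein and B. Youssin, \emph{Splitting fields of $G$-varieties}, Pacific J. Math. 200 (2001).

\bibitem[Sal99]{Sal} D. Saltman, \emph{Lectures on division algebras}, CBMS Regional Conference Series 94, Amer. Math. Soc., 1999.

\bibitem[ST68]{ST} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968).

\bibitem[TA85]{TA} J.-P. Tignol and S. A. Amitsur, \emph{Kummer subfields of Malcev--Neumann division algebras}, Israel J. Math. 50 (1985).

\bibitem[TW15]{TW} J.-P. Tignol and A. Wadsworth, \emph{Value functions on simple algebras, and associated graded rings}, Springer, 2015.

\end{thebibliography}

\end{document}
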